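# Characterizing $k$-Planarity in Minor-Closed Graph Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph is $k$-planar if it can be drawn with at most $k$ crossings on each edge. Since this property is hard to test, one would like structural conditions that guarantee it. Bounded degree and an excluded minor are known to guarantee a constant number of crossings per edge *on average*. We determine exactly when they guarantee a constant number on *every* edge. The graphs of a minor-closed class are $k$-planar, with $k$ depending only on the class and the maximum degree, if and only if the class misses some projective-planar graph and some graph that is planar after deleting one edge. In every other case, some $n$-vertex graphs of maximum degree three in the class need $n^{\Omega(1)}$ crossings on one edge. The lower bound extends to all surfaces. As a consequence, the graphs of one surface are first-order transducible from those of another only if they all embed in it. In particular, toroidal graphs are not transducible from planar graphs.

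## 1 Introduction

Research on graph drawing beyond planarity asks which graphs can be drawn when crossings are allowed but locally restricted. Its central family is that of the *$k$-planar graphs*, which have drawings with at most $k$ crossings per edge. They have $O(\sqrt{k}\,n)$ edges [15]. Recognizing them is NP-hard for every $k\ge 1$ [21]. For $k=1$ this holds even for *near-planar* graphs, that is, graphs with an edge whose deletion leaves a planar graph [3]. At maximum density the problem becomes easier. Optimal 1-planar graphs can be recognized in linear time [2]. Förster, Kaufmann and Raftopoulou [8] achieved the same for simple optimal 2-planar graphs, by recovering a crossing-free skeleton that every such graph must have.

Much less is known about what makes a *sparse* graph $k$-planar. Graphs of bounded degree and bounded genus can be drawn in the plane with $O(n)$ crossings [1, 16]. Wood and Telle [22] extended this to bounded-degree graphs with any excluded minor. For bounded degree and bounded treewidth, they also bounded the number of crossings on each edge. To our knowledge, it was open whether such a bound holds for bounded-degree graphs on the torus. The usual certificates against $k$-planarity, such as high density, large separators or large layered treewidth [6], do not occur in these graphs. The usual way to make an edge uncrossable, replacing it by many paths of length two, needs high degree.

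The same question arises in logic. Three-dimensional grids cannot be obtained from planar graphs by a first-order transduction [10, 11], and treewidth yields a strict hierarchy under transductions [9]. For genus the question remained open. Hliněný and Jedelský [12] linked transductions to drawings with few crossings per edge. They proposed this link as a way to show that toroidal graphs are not transducible from planar graphs.

**Our contribution.** We answer the drawing question for every minor-closed class $\mathcal G$ (Theorem 1).

- If $\mathcal G$ misses a near-planar graph and a projective-planar graph, then its members of maximum degree $\Delta$ are $f(\Delta)$-planar for some function $f$.
- Otherwise $\mathcal G$ contains $n$-vertex graphs of maximum degree three that need $\Omega(n^{1/66})$ crossings on some edge.

Thus one edge added to a planar graph of maximum degree three can force polynomially many crossings on a single edge. We also settle the drawing question and the transduction question for every pair of surfaces (Theorem 2).

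The lower bound rests on a new planar configuration of bounded degree that takes the role of an uncrossable edge. It is combined with the classical parity method of Hanani and Tutte. The upper bound uses the Graph Minors structure theorem and a recursion on well-linked sets in the style of [19]. The idea of controlling apex vertices by excluding a near-planar minor appears in work of Morelle, Protopapas, Thilikos and Wiederrecht [14]. We prove the form that we need directly.

**Paper organization.** Section 2 collects notation and known tools. Section 3 introduces the THICKET configuration, on which the lower bound is built. Section 4 contains the decomposition step of the upper bound. Section 5 proves the main theorems, and Section 6 lists open problems. Statements marked $(\ast)$ are proved in the appendix.

## 2 Preliminaries

Graphs are finite and simple, except that contractions keep parallel edges and discard loops. A multigraph belongs to a class if its underlying simple graph does. A graph is *subcubic* if its maximum degree is at most three. Two edges are *independent* if they have no common end.

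Surfaces are compact, connected and without boundary, and we identify drawings in the plane with drawings on the sphere. In a *drawing*, edges are simple curves with finitely many crossings, each a proper crossing of two edges. A graph is *$k$-planar on $\Sigma$* if it has a drawing on $\Sigma$ with at most $k$ crossings per edge. Adjacent edges may cross, and two edges may cross repeatedly. Forbidding this does not affect Theorem 1, by [13].

A *chain* is a set of edges, and chains are added modulo 2. A chain is *even* if all its degrees are even. A *cut* is the set of edges between a vertex set and its complement. Recall that a chain is a cut if and only if it meets every cycle in an even number of edges. For vertex-disjoint chains $a,b$ in a drawing, $I(a,b)\in\mathbb Z_2$ is the parity of the number of crossings between them. It is additive in both arguments. Homology modulo 2 gives the following.

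**Property 2.1.** *For a drawing on a surface of Euler genus $g$, there is a linear map $z\mapsto[z]$ from the even chains to $\mathbb Z_2^g$ such that $I(z,z')=0$ whenever $z,z'$ are vertex-disjoint even chains and $[z]=0$.*

**Property 2.2** (weak Hanani–Tutte theorem [4, 17]). *A graph that can be drawn on $\Sigma$ so that every two edges cross an even number of times embeds in $\Sigma$.*

**Corollary 2.1** $(\ast)$. *Let $G$ be drawn on $\Sigma$ and let $X$ be subcubic. Map the vertices of $X$ to distinct vertices of $G$, and each edge of $X$ to a path that joins the images of its ends and contains no other image. If the paths of any two independent edges are vertex-disjoint and cross evenly, then $X$ embeds in $\Sigma$.*

The next two lemmas are standard.

**Lemma 2.1** $(\ast)$. *Let $H$ be $k$-planar on $\Sigma$. Map the vertices of $G$ to vertices of $H$, and each edge of $G$ to a path of length at most $c$ between the images of its ends. If each vertex of $H$ lies on at most $c$ of these paths, then $G$ is $c^2(k+1)$-planar on $\Sigma$.*

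**Lemma 2.2** $(\ast)$. *For every near-planar graph $J$ there is an $r\ge3$ with the following property. Take a plane graph formed by $r$ disjoint nested cycles $C_1,\dots,C_r$ and $r$ disjoint paths from $C_1$ to $C_r$. Add one more path from $C_1$ to $C_r$, internally disjoint from this graph. Then the result contains $J$ as a minor.*

For the upper bound we need two theorems of Robertson and Seymour.

**Property 2.3** ([18]). *Let $M$ embed in a surface $\Sigma$ other than the sphere. There is a constant $c$ such that every graph embedded in $\Sigma$ either has $M$ as a minor, or is met in at most $c$ points by some non-contractible simple closed curve.*

A *separation* of $G$ is a pair $(Y,Y')$ with $Y\cup Y'=V(G)$ and no edge between $Y\setminus Y'$ and $Y'\setminus Y$. Its *order* is $|Y\cap Y'|$. A *tangle of order $\theta$* is a set of separations of order less than $\theta$ that contains $(Y,Y')$ or $(Y',Y)$ for each such separation, and that has no three members with $G[Y_1]\cup G[Y_2]\cup G[Y_3]=G$.

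**Property 2.4** ([20], in the formulation of [5]). *For every proper minor-closed class $\mathcal G$ there are constants $\alpha,\theta_0$ as follows. Let $G\in\mathcal G$ have a tangle $\mathcal T$ of order at least $\theta_0$. Then there is a set $A$ of at most $\alpha$ vertices such that $G-A$ is the union of edge-disjoint subgraphs $G_0,\dots,G_m$ satisfying these conditions.*

1. *$G_0$ is embedded in a surface of Euler genus at most $\alpha$. The graphs $G_1,\dots,G_m$ meet each other only in $G_0$. There are $m$ closed discs with disjoint interiors, and the $i$-th disc meets $G_0$ exactly in the set $\Omega_i=V(G_i\cap G_0)$, which lies on its boundary.*
2. *Each $G_i$ with $i\geq1$ is a flap or a vortex, and there are at most $\alpha$ vortices. A flap has $|\Omega_i|\le3$. A vortex has a path decomposition $(B_1,\dots,B_q)$ with $v_j\in B_j$ and $|B_j\cap B_{j+1}|\le\alpha$, where $v_1,\dots,v_q$ lists $\Omega_i$ in boundary order.*
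3. *For no $(Y,Y')\in\mathcal T$ with $A\subseteq Y\cap Y'$ is $Y'\setminus A$ contained in a flap or in a bag of a vortex.*

## 3 The THICKET configuration

In this section we construct planar graphs that cannot be drawn across each other with few crossings per edge.

A THICKET has three parameters $(N,\ell,w)$, where $w\ge3$. Start with the $N\times N$ grid $\Gamma$, and make each of its vertices the root of its own complete binary tree of depth $\ell$. Draw each tree inside an incident square of $\Gamma$. We call this plane graph the *skeleton*. We thicken it in three steps.

- Around every skeleton vertex, draw $w$ small concentric circles, its *rings*.
- Along every skeleton edge $uv$, draw $w-1$ parallel curves from the innermost ring of $u$ to the innermost ring of $v$. These curves and the edge itself are the $w$ *lanes* of $uv$.
- Turn all intersection points into vertices.

The result is planar and has maximum degree at most six. Each skeleton edge becomes a path of $2w+1\le3w$ edges, and we identify it with this path. We allow the rings to carry additional subdivision vertices.

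**Lemma 3.1.** *Let $Y$ be a cut of a THICKET with $|Y|<w$. Then all leaves of the skeleton whose incident skeleton edge avoids $Y$ lie on the same side of $Y$.*

*Proof.* Every skeleton vertex has a ring that avoids $Y$, and every skeleton edge has a lane that avoids $Y$. A lane of $uv$ meets all rings of $u$ and of $v$. Since the skeleton is connected, all rings that avoid $Y$ lie on the same side. The skeleton edge at a leaf meets all rings of that leaf, and the claim follows. ∎

A random path is *spread* if it contains any given vertex with probability at most $2/N$. We show that spread paths in two THICKETs of very different widths almost always cross evenly. The trees are large enough to contain leaves that the narrower grid does not touch. They are also shallow enough for these leaves to be close to each other.

**Lemma 3.2.** *Let $T,T'$ be vertex-disjoint THICKETs with parameters $(N,\ell,w)$ and $(N,\ell,w')$ and with grids $\Gamma,\Gamma'$. Let $T\cup T'$ be drawn on a surface of Euler genus at most $g$ with at most $k\geq 1$ crossings per edge. Put $K=3kw$ and $L=3kw'(2\ell+1)$, and assume that*
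$$w'>4(g+1)K,\qquad 2^\ell>2N^2K,\qquad N>L.$$
*If $P$ and $Q$ are independent spread paths in $\Gamma$ and $\Gamma'$, then*
$$\Pr[I(P,Q)=1]\le(16g+10)\,KL/N.$$

*Proof.* Every edge of $\Gamma$ has at most $K$ crossings, so $\Gamma$ has at most $2N^2K$ crossings in total. Hence the tree of each vertex $v$ of $\Gamma'$ has a leaf whose skeleton edge is not crossed by $\Gamma$. Fix such a leaf, and let $\tau_v$ be the skeleton path from $v$ to it. For an edge $f=uv$ of $\Gamma'$ put
$$\pi_f=\tau_u+f+\tau_v .$$
This path joins two chosen leaves and has at most $L$ crossings.

Choose at most $g$ squares of $\Gamma$ whose classes span the classes of all squares. Let $E_0$ be the set of their at most $4g$ grid edges.

We claim that *if $\pi_f$ is not crossed by $E_0$, then $Y_f=\{e\in E(\Gamma): I(e,\pi_f)=1\}$ is a cut of $\Gamma$.* Let $C$ be a square of $\Gamma$. By adding some of the chosen squares to $C$, we obtain an even chain $z$ with $[z]=0$ and with at most $4(g+1)K<w'$ crossings. By Property 2.1, the edges of $T'$ that cross $z$ an odd number of times form a cut of $T'$. By Lemma 3.1, both ends of $\pi_f$ lie on the same side of this cut. Thus $I(z,\pi_f)=0$. Since $E_0$ does not cross $\pi_f$, also $I(C,\pi_f)=0$. The squares generate all cycles of $\Gamma$, which proves the claim.

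For each vertex $a$ of $\Gamma$, fix a horizontal path $E_a$ of $L$ grid edges that contains $a$. Suppose that a cut of $\Gamma$ with at most $L$ edges avoids $E_a\cup E_{a'}$. It also avoids one of the $L+1$ columns that meet $E_a$, one of the columns that meet $E_{a'}$, and one of the $N$ rows. So $a$ and $a'$ lie on the same side. Let now $a,a'$ be the ends of $P$. As $|Y_f|\le L$, we obtain
$$I(P,\pi_f)=0\quad\text{unless $\pi_f$ is crossed by }E_0\cup E_a\cup E_{a'}. \tag{1}$$

If $b,b'$ are the ends of $Q$, then
$$Q=\tau_b+\tau_{b'}+\sum_{f\in Q}\pi_f .$$
By (1), we have $I(P,Q)=0$ unless one of two events occurs.

- $Q$ contains a vertex $v$ such that $E_0\cup E_a\cup E_{a'}$ crosses $\tau_v$ or a grid edge at $v$. Given $P$, there are at most $2K(4g+2L)$ such vertices.
- $P$ crosses $\tau_b$ or $\tau_{b'}$. Given $Q$, at most $L$ edges of $\Gamma$ do so.

Since $P$ and $Q$ are independent and spread, these events have total probability at most $\frac2N(8gK+4KL+L)\le(16g+10)KL/N$. ∎

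## 4 Identifying Drawable Quotients

Throughout this section, $\mathcal G$ is a minor-closed class that misses a near-planar graph $J$ and a projective-planar graph $M$. We fix $\Delta\geq 3$ and take $r$ from Lemma 2.2.

A *rooted graph* is a connected multigraph $G\in\mathcal G$ with a root $\rho$, such that $G-\rho$ is simple and all vertices other than $\rho$ have degree at most $\Delta$. We write $d$ for the degree of $\rho$. For a set $U$ of non-root vertices, let $\overline U$ be the set of the other non-root vertices. Let $\mu(U)$ count the edges from $U$ to $\rho$, and let $\lambda(U)$ count the edges from $U$ to $\overline U$. The *boundary* of $U$ is $\partial U=\mu(U)+\lambda(U)$. We call $G$ *well linked* if
$$\min\{\mu(U),\mu(\overline U)\}\le\lambda(U)\quad\text{for all }U. \tag{2}$$

A *division* of $G$ is a partition of the non-root vertices into connected *parts*. Its *quotient* is obtained by contracting each part to a vertex. Condition (2) passes to quotients. Our goal is a division whose quotient can be drawn with few crossings per edge and whose parts have boundary less than $d$.

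The *distance* between two points in a drawing is the least number of crossings with edges on a curve that joins them. Here the interior of the curve has to avoid vertices and crossing points. A drawing is *$t$-tame* if it has at most $t$ crossings per edge and there are at most $t$ points off the drawing, called *centers*, such that every crossing has distance at most $t$ from a center.

**Lemma 4.1** $(\ast)$. *There is a constant $t=t(\mathcal G,\Delta)\geq4$ such that every well-linked rooted graph with $d>t$ has a division with the following properties. All parts have boundary at most $t$. The quotient $H$ has a set $F$ of at most $t$ edges such that every component of $H-\rho-F$ has a $t$-tame drawing on the sphere.*

It remains to insert $F$ and the root. The next lemma does this after a few more contractions.

**Lemma 4.2.** *There are constants $s$ and $k_0$, depending only on $\mathcal G$ and $\Delta$, such that every rooted graph with $s<d\le s\Delta$ has a division whose quotient is $k_0$-planar and whose parts have boundary less than $d$.*

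*Proof.* Put $s=2(r+1)t$. In this proof, *bounded* means bounded in terms of $\mathcal G$ and $\Delta$.

If (2) fails for some $U$, then $\partial U<d$ and $\partial\overline U<d$. The components of $G[U]$ and $G[\overline U]$ then form a division whose quotient has fewer than $2d$ edges, and we are done. So let $G$ be well linked, and take $H$ and $F$ from Lemma 4.1. It suffices to find a suitable division of $H$.

*The division.* Let $H_1$ be a component of $H-\rho-F$ that maximizes $\mu$, and fix its tame drawing. By (2), every other component has boundary at most $2t$. We make each of them a part.

Let $Z$ be the set of vertices of $H_1$ that are adjacent to $\rho$ or incident with $F$. Then $|Z|\le d+2t$. For $z\in Z$, let $U_z$ be an inclusion-maximal set that contains $z$, is connected in $H_1$, and has boundary at most $s$ in $H$. Such a set exists because $\partial\{z\}\le t$. Put $U^*=\bigcup_z U_z$.

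Counting edges shows that $\partial(U\setminus U')+\partial(U'\setminus U)\le\partial U+\partial U'$ for all $U,U'$. So if two sets of boundary at most $s$ intersect, we can remove their intersection from one of them and keep its boundary at most $s$. Repeating this partitions $U^*$ into at most $|Z|$ sets of boundary at most $s$. Their components become parts. Finally, each vertex of $R=H_1-U^*$ forms a part by itself.

All parts have boundary at most $s<d$. The quotient consists of $R$ and at most $d+t+s|Z|$ further edges. We draw $R$ as in the drawing of $H_1$.

*Claim. If $y,y'\in V(R)$ have neighbors in the same component of $H-V(R)$, then their distance in the drawing of $R$ is bounded.*

Assume that the distance is large. Turn the crossings of $R$ into vertices, and choose faces $\phi$ and $\phi'$ incident with $y$ and $y'$. Let $m\geq 1$ be at most the dual distance of these faces. The edges between faces at dual distances $m-1$ and $m$ from $\phi$ contain a cycle that separates $\phi$ from $\phi'$. All degrees are at most $t$, so two such cycles are disjoint if their values of $m$ differ by more than $t$. We thus get many disjoint nested cycles, which divide the sphere into a sequence of zones.

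Every crossing of $H_1$ lies within $t+1$ zones of a center. Hence only a bounded number of closed zones contain a crossing of $H_1$ or a vertex of $Z\cup\{y,y'\}$. So there are consecutive cycles $C_0,\dots,C_{r+1}$ such that the closed annulus $\mathcal A$ between $C_0$ and $C_{r+1}$ contains none of these points. Say that $y$ lies beyond $C_0$ and $y'$ lies beyond $C_{r+1}$.

The $C_i$ are cycles of $R$, and no edge of $H_1$ crosses them. Each $U_z$ is connected in $H_1$, avoids $R$ and contains $z\notin\mathcal A$. It therefore avoids $\mathcal A$. Consequently, a path from $y$ to $y'$ through $H-V(R)$ uses no vertex of $\mathcal A$. This has two consequences.

- Since $H_1$ is connected, $H$ contains a path from $C_1$ to $C_r$ whose inner vertices avoid the closed annulus between $C_1$ and $C_r$.
- The path from $y$ to $y'$ must leave $H_1$ and enter it again. So there are vertices $z\in Z$ beyond $C_0$ and $z'\in Z$ beyond $C_{r+1}$.

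By the first consequence and Lemma 2.2, the annulus between $C_1$ and $C_r$ does not contain $r$ disjoint paths from $C_1$ to $C_r$. By Menger's theorem, it contains a set $S$ of fewer than $r$ vertices that separates $C_0$ from $C_{r+1}$ in $H_1$. Let $Y$ and $Y'$ be the components of $H_1-S$ that contain $C_0$ and $C_{r+1}$. Since $H_1$ is connected, $Y$ contains all vertices beyond $C_0$. Thus $Y\supsetneq U_z$, and likewise $Y'\supsetneq U_{z'}$.

Both $\lambda(Y)$ and $\lambda(Y')$ are at most $rt+t=s/2$. By (2), one of $\mu(Y)$ and $\mu(Y')$ is at most $s/2$. So $Y$ or $Y'$ has boundary at most $s$. This contradicts the maximality of $U_z$ or $U_{z'}$ and proves the claim.

*The drawing.* If $R$ is empty, the quotient has bounded size. Otherwise, for each component of $H-V(R)$, place its vertices of the quotient next to one of its neighbors in $R$. By the claim, each missing edge can be drawn with a bounded number of crossings with $R$. The missing edges then consist of a bounded number of pieces, each inside one cell of the drawing of $R$. In every cell, lead the ends of all pieces by disjoint arcs to one small disc, and connect them there by chords. Any two pieces now cross at most once. So every edge has a bounded number of crossings. ∎

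## 5 The Characterization

We can now prove our main result.

**Theorem 1.** *Let $\mathcal G$ be a minor-closed class of graphs.*

1. *If $\mathcal G$ contains all near-planar graphs or all projective-planar graphs, then it contains $n$-vertex subcubic graphs every drawing of which in the plane has an edge with $\Omega(n^{1/66})$ crossings.*
2. *Otherwise there is a function $f$ such that every graph in $\mathcal G$ of maximum degree at most $\Delta$ is $f(\Delta)$-planar.*

Sections 5.1 and 5.2 prove the two parts. Section 5.3 treats other surfaces and transductions.

### 5.1 Lower Bound

**Lemma 5.1.** *Let $X$ be a subcubic graph on $h$ vertices that does not embed in $\Sigma$, and let $p\ge0$. The following hold for all $k\ge1$, with implicit constants depending on $X$, $\Sigma$ and $p$.*

(a) *If $X$ embeds in $\Sigma'$, then some subcubic graph with $O(k^{11h})$ vertices embeds in $\Sigma'$ and is not $k$-planar on $\Sigma$, even after deleting any set of at most $p$ edges.*

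(b) *If $X-e_0$ embeds in $\Sigma$ for some edge $e_0$, then some subcubic graph with $O(k^{11h})$ vertices is not $k$-planar on $\Sigma$, but embeds in $\Sigma$ after deleting one edge.*

*Proof.* We first construct graphs of maximum degree six. In case (b), put $p=0$. Let $g$ be the Euler genus of $\Sigma$ plus $2p$, and let $V(X)=\{1,\dots,h\}$. For a large constant $c_0$, put
$$w_i=3\bigl(13(g+1)k\bigr)^{i-1},\qquad N=c_0k^{2h}.$$
Let $\ell$ be minimum with $2^\ell>2N^2w_h$, and put $L^*=3kw_h(2\ell+1)$. Then
$$\frac{w_hL^*}{N}=O\!\left(\frac{\log(c_0k)}{c_0k}\right), \tag{3}$$
where the implicit constant does not depend on $c_0$. By the choice of $c_0$, we can make (3) as small as we wish for all $k$ at once. In particular, the assumptions of Lemma 3.2 hold for $w=w_i$ and $w'=w_j$ whenever $i<j$. Moreover, $K\le w_h$ and $L\le L^*$ in that lemma.

*The graph.* Take the given embedding of $X$, or of $X-e_0$. Replace each vertex $i$ by a THICKET with parameters $(N,\ell,w_i)$ and grid $\Gamma_i$. Assign distinct sides of $\Gamma_i$ to the edges of $X$ at $i$, respecting the cyclic order of the embedded edges. Replace each embedded edge $ij$ by $N$ non-crossing *links* that match the two sides assigned to it.

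In case (b), make each of the two sides assigned to $e_0$ the set of leaves of a balanced binary tree, drawn outside the grid. Join the roots of these two trees by an edge $e^*$.

Wherever a link or an edge of these trees meets a ring, insert a vertex. The resulting graph $G$ has maximum degree at most six. Its number of vertices is
$$O(N^22^\ell w_h^2)=O(N^4w_h^3)=O(k^{11h}).$$
In case (a), $G$ embeds in $\Sigma'$. In case (b), $G-e^*$ embeds in $\Sigma$.

*A random copy of $X$.* All of the following choices are uniform and independent. For each $i$, choose a vertex $x_i$ of $\Gamma_i$. For each embedded edge, choose one of its links as its *connector*. For $e_0$, choose a leaf in each of the two trees, and let the connector be the path between them through $e^*$.

Join $x_i$ inside $\Gamma_i$ to the end of each incident connector, going first parallel and then perpendicular to the relevant side. Such a *grid path* lies in the union of a uniformly random row and a uniformly random column, so it is spread.

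The *route* of an edge $ij$ is the path from $x_i$ to $x_j$ formed by three *segments*: two grid paths and the connector. All segments are spread, except for the connector of $e_0$. The routes of independent edges of $X$ are vertex-disjoint and stochastically independent.

*Crossings between routes.* Suppose that $G-F$ has a drawing on $\Sigma$ with at most $k$ crossings per edge, where $|F|\le p$. Draw each edge of $F$ without crossings on a new handle. This gives a drawing of $G$ on a surface of Euler genus at most $g$. Consider two segments that belong to independent edges of $X$.

- If both are grid paths, they lie in different THICKETs. By Lemma 3.2, they cross an odd number of times with probability $O(w_hL^*/N)$.
- Otherwise we can name them so that the first is a connector and the second is spread. A connector has at most $L^*$ crossings. So the two segments cross with probability at most $2L^*/N$.

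In addition, each segment uses an edge of $F$ with probability at most $2p/N$. The number of segments is constant. By (3), for large $c_0$ there is an outcome in which all routes avoid $F$ and the routes of independent edges cross evenly. These routes lie in the original drawing on $\Sigma$. By Corollary 2.1, $X$ embeds in $\Sigma$, a contradiction.

*Reducing the degree.* Replace each vertex of degree $q\ge4$ by a path on $q$ vertices, and attach its edges to these vertices in their cyclic order. The resulting graph $G'$ is subcubic and has the same embedding property as $G$. The graph $G$ maps to $G'$ as in Lemma 2.1 with $c=11$, and deleting $p$ edges of $G'$ destroys at most $6p$ of the paths. So it suffices to construct $G$ for $121(k+1)$ and $6p$ in place of $k$ and $p$. ∎

Part 1 of Theorem 1 follows by taking $X=K_{3,3}$ and the sphere for $\Sigma$. Indeed, $K_{3,3}$ has six vertices and is both projective-planar and near-planar. Isolated vertices can be added to reach exactly $n$ vertices.

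### 5.2 Upper Bound

Take $s$ and $k_0$ from Lemma 4.2, and put $D=s\Delta$ and $\kappa=k_0+2D$. We prove the following by induction on the number of vertices.

*Every rooted graph $G$ with $d\le D$ has a drawing on the sphere in which the edges at the root have at most $(d+1)\kappa$ crossings each, and all edges have at most $3(D+1)\kappa$ crossings each.*

Applied to each component with an arbitrary root, this gives part 2 of Theorem 1. The statement is trivial for a single vertex.

**Case 1: $1\le d\le s$.** Contract $\rho$ and its neighbors to a new root. At most $D$ edges are incident with the contracted set, so the induction hypothesis applies. Undo the contraction inside a small disc around the new root, so that any two edges cross at most once there. The edges at $\rho$ lie inside the disc and have at most $D$ crossings. The edges that leave the disc have at most $(D+1)\kappa+D$ crossings. Edges outside the disc are unchanged.

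**Case 2: $d>s$.** Take the division from Lemma 4.2. If $G-U$ is disconnected for some part $U$, add to $U$ all components of $G-U$ that do not contain $\rho$. These components are unions of parts. The boundary of $U$ does not increase, and the new quotient is a subgraph of the old one. So we may assume that $G-U$ is connected for every part $U$.

Contracting $G-U$ to a root yields a rooted graph $G_U$ with root degree $\partial U<d$. It has fewer vertices than $G$, because the set of all non-root vertices has boundary $d$. Draw $G_U$ by induction and remove a small open disc around its root. Insert the remaining disc in place of the vertex $U$ in the drawing of the quotient. Connect the corresponding edge ends in a thin annulus, so that any two of them cross at most once.

An edge at $\rho$ now has at most $k_0+D+d\kappa\le(d+1)\kappa$ crossings. An edge between two parts has at most $k_0+2D+2d\kappa\le(2D+1)\kappa$ crossings. Edges inside a part receive no new crossings. This completes the proof of Theorem 1. ∎

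For example, $K_q$-minor-free graphs fall under part 2 exactly when $q\le5$, and $K_{3,q}$-minor-free graphs exactly when $q\le4$. Indeed, $K_5$ and $K_{3,4}$ are projective-planar and are minors of near-planar graphs. On the other hand, no near-planar graph has a $K_6$ minor, and $K_{3,5}$ is not projective-planar.

### 5.3 Surfaces and Transductions

A *first-order transduction* takes a bounded number of copies of a graph, colors the vertices arbitrarily, redefines adjacency by a fixed first-order formula, and passes to an induced subgraph. A class $\mathcal D$ is *transducible* from a class $\mathcal C$ if a single transduction produces all graphs of $\mathcal D$ from graphs of $\mathcal C$.

We use the following theorem of Gajarský, Gładkowski, Jedelský, Pilipczuk and Toruńczyk. It applies to the graphs of a fixed surface, since these have bounded expansion.

**Property 5.1** ([9]). *Let $\mathcal D$ exclude some complete bipartite graph as a subgraph and be transducible from a class $\mathcal C$ of bounded expansion. Then there is a constant $c$ as follows. For every $G\in\mathcal D$ there is an $H\in\mathcal C$ such that the vertices of $G$ can be represented by connected subgraphs of radius at most $c$ in $H$ plus a universal vertex. Each vertex lies in at most $c$ of these subgraphs, and the subgraphs of adjacent vertices intersect or are joined by an edge.*

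**Theorem 2.** *For any two surfaces $\Sigma$ and $\Sigma'$, the following are equivalent.*

1. *Every graph that embeds in $\Sigma'$ embeds in $\Sigma$.*
2. *For some $k$, every subcubic graph that embeds in $\Sigma'$ is $k$-planar on $\Sigma$.*
3. *The graphs that embed in $\Sigma'$ are transducible from the graphs that embed in $\Sigma$.*

*If these conditions fail, then some $n$-vertex subcubic graphs on $\Sigma'$ need $n^{\Omega(1)}$ crossings on one edge in every drawing on $\Sigma$.*

*Proof.* Condition 1 clearly implies the other two. Suppose that some graph embeds in $\Sigma'$ but not in $\Sigma$. Replacing its vertices by paths gives a subcubic graph $X$ on $\Sigma'$ that contains it as a minor. So $X$ does not embed in $\Sigma$. Lemma 5.1(a) then refutes condition 2 and gives the polynomial bound.

Suppose that condition 3 holds nevertheless. Apply Property 5.1 to the subcubic graphs $G$ on $\Sigma'$. The subgraphs of at most $c$ vertices of $G$ contain the universal vertex. Delete the at most $3c$ edges at these vertices. Every other edge $uv$ corresponds to a path of length at most $2c+1$ in $H$, which joins the centers of the subgraphs of $u$ and $v$ and uses only their vertices. Each vertex of $H$ lies on at most $3c$ such paths. By Lemma 2.1, the remaining graph is $(3c+1)^2$-planar on $\Sigma$. This contradicts Lemma 5.1(a) with $p=3c$. ∎

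By Euler's formula, condition 1 fails whenever $\Sigma'$ has larger Euler genus than $\Sigma$. So Euler genus defines a strict hierarchy under transductions, and toroidal graphs are not transducible from planar graphs. Condition 1 also fails if $\Sigma'$ is the projective plane and $\Sigma$ is any orientable surface, since projective-planar graphs have unbounded orientable genus [7].

## 6 Conclusions

We characterized the minor-closed classes in which bounded degree implies $k$-planarity. In each class, the worst-case number of crossings per edge at bounded degree is either constant or polynomial.

We did not optimize the exponent $1/66$, and the correct exponent for subcubic near-planar or toroidal graphs remains open. It would also be interesting to find the best dependence on $\Delta$ in Theorem 1, together with a linear-time algorithm that computes the drawing. Finally, one may ask for the analogue of Theorem 1 for drawings on an arbitrary fixed surface.

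## A Omitted Proofs from Section 2

*Proof of Corollary 2.1.* Draw each edge of $X$ along its path, and perturb overlapping paths slightly. Independent edges still cross evenly. Remove each self-crossing by reconnecting the curve so that the resulting loop is traversed in reverse. This keeps all crossings with other edges.

At a vertex of degree at most three, any two edges are consecutive. Exchanging them close to the vertex changes the crossing parity of this pair only. So we can make all pairs cross evenly, and Property 2.2 applies. ∎

*Proof of Lemma 2.1.* Replace the vertices of $H$ by small discs and its edges by thin bands. Place each vertex of $G$ in the disc of its image. Draw each edge along its path, parallel to the other edges inside bands and straight inside discs. It receives at most $c^2k$ crossings in bands and at most $(c+1)(c-1)$ crossings in discs. Self-crossings are removed by cutting off loops. ∎

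*Proof of Lemma 2.2.* Let $J-uv$ be planar, and draw it on the sphere with $u$ and $v$ at the poles. For large $r$, the cylindrical grid of $r$ parallels and $r$ meridians contains $J-uv$ as a minor, with the first and last parallel in the branch sets of $u$ and $v$. The additional path will supply the edge $uv$. So it suffices to reduce the given plane graph to this grid without deleting edges of $C_1$ or $C_r$.

We may assume that the $r$ paths meet $C_1$ and $C_r$ only in their ends. Delete and contract edges for as long as such a system of cycles and paths survives. Afterwards every vertex lies on both a cycle and a path, and no edge lies on both. No path edge joins two vertices of the same cycle, since that cycle could be rerouted through it and an edge could be deleted. So every path edge joins consecutive cycles.

Suppose that some path meets a cycle twice. Then some path has a subpath $abc$ with $a,c\in C_i$ and $b\in C_{i+1}$. Choose it with $i$ minimum, and note that $i>1$. This subpath and an arc of $C_i$ bound a disc between $C_i$ and $C_{i+1}$. If the arc had an inner vertex, both path edges at that vertex would lead to $C_{i-1}$, contrary to the choice of $i$. So the arc is a single edge. We can reroute the path along it and delete $ab$ and $bc$, a contradiction.

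Hence every path meets every cycle exactly once, and the graph is the cylindrical grid. ∎

## B Omitted Proofs from Section 4

*Proof of Lemma 4.1.* Here *bounded* means bounded in terms of $\mathcal G$ and $\Delta$, independently of $d$. A drawing is *tame* if it is $t'$-tame for a bounded $t'$. Take $\alpha,\theta_0$ from Property 2.4 and put $\theta=\max\{\theta_0,3\alpha+4\}$. We will choose $t\ge6\theta\Delta$, so we may assume that $d>6\theta\Delta$.

*A tangle.* Let $(Y,Y')$ be a separation of $G-\rho$ of order less than $\theta$. Then $\lambda(Y\setminus Y')\le\theta\Delta$ and $\mu(Y\cap Y')\le\theta\Delta$. By (2), one of $\mu(Y)$ and $\mu(Y')$ is at most $2\theta\Delta$. Three sets with $\mu\le2\theta\Delta$ cannot cover all non-root vertices. So the separations with $\mu(Y)\le2\theta\Delta$ form a tangle of order $\theta$ in $G-\rho$. We apply Property 2.4 to it.

*The division.* Call a vertex *kept* if it lies in $A$, in $G_0$, or in two bags of a vortex. A flap contains at most three kept vertices, and a bag contains at most $2\alpha+1$. Together with $A$, these vertices separate the flap or bag from the rest of $G-\rho$. By condition 3 of Property 2.4, every flap and every bag therefore has $\mu\le2\theta\Delta$.

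Each component formed by the vertices of $G-\rho$ that are not kept lies in a single flap or bag. So it has bounded boundary. If it has a kept neighbor outside $A$, contract it into one such neighbor. Otherwise contract it to a single vertex. A kept vertex absorbs at most $\Delta$ components. Hence all non-root vertices of the quotient $H$ have bounded degree. Let $F$ initially consist of the at most $\alpha\Delta$ edges of $H-\rho$ at $A$.

*A tame drawing on a surface.* We extend the embedding of $G_0$ to a drawing of $H-\rho-F$. Isolated vertices can be placed anywhere. Each flap now consists of edges between at most three vertices on the boundary of its disc, and we draw these without crossings.

In a vortex, every bag now has at most $2\alpha+1$ vertices, and each edge has both ends in one bag. Give each vertex the index of a bag that contains it, where $v_j$ gets index $j$. An edge from an index at most $j$ to an index greater than $j$ has an end in $B_j\cap B_{j+1}$. So for each $j$ there is only a bounded number of such edges.

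Regard the disc of the vortex as a round disc. Place the vertices of index $j$ very close to $v_j$, in general position. Draw the edges straight, bending parallel edges slightly. A chord of the disc passes through at most two of the vertex clusters and splits the others into two cyclic intervals. Hence it meets a bounded number of edges. With one center in each vortex disc, the drawing is tame.

*Reducing the genus.* Suppose that a subgraph of $H-\rho$ has a tame drawing on a surface of bounded Euler genus other than the sphere. If the surface is orientable, then $J$ embeds in it, and otherwise $M$ does. Apply Property 2.3 to the subgraph of uncrossed edges, and perturb the resulting curve. Since degrees are bounded, we obtain a non-contractible closed curve $\gamma$ that avoids vertices and crossing points. It intersects uncrossed edges a bounded number of times, and crossed edges finitely many times.

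We turn $\gamma$ into a non-contractible curve with a bounded number of intersections in total. There is nothing to do if $\gamma$ avoids the crossed edges. Otherwise, mark a point of $\gamma$ next to each intersection with a crossed edge. Following that edge to its nearest crossing shows that the marked point has bounded distance from a center. At each marked point, insert a detour to such a center and back.

The resulting curve is homotopic to $\gamma$. It is a closed walk in an auxiliary multigraph whose vertices are the centers and whose edges are curves with a bounded number of intersections. Some cycle of this multigraph, possibly a loop, must be non-contractible. Its length is at most the number of centers, so it is the curve we want. By splitting it at self-intersections, we may assume that it is simple.

Delete the edges that this curve intersects and add them to $F$. Cut the surface along the curve, close each hole with a disc, and put a new center in each such disc. We obtain one or two surfaces, each of smaller Euler genus. The drawings on them are tame, since a curve from a crossing to its old center either survives or reaches one of the new discs.

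After a bounded number of such steps, all surfaces are spheres and $F$ is still bounded. It remains to choose $t$ larger than all the bounds above. ∎
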